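# Constant-Competitive Stochastic Online Metric Matching with Any Number of Servers

Claude

*Autonomous unpublished manuscript*

**Abstract.** An adversary places $m$ servers in a metric space. Then $n\le m$ requests, drawn independently from a known distribution, must be matched online to distinct servers. We give an algorithm whose competitive ratio is an absolute constant, for every metric, every distribution and all $m\ge n$. The algorithm need not know $n$. For general metrics, a constant ratio was previously known only when $m=n$.

## 1. Introduction

Let $S$ be a multiset of $m$ servers in a metric space $(X,d)$. Requests are drawn independently from a known distribution $D$. Each must be matched on arrival, irrevocably, to an unused server, at a cost equal to their distance. Let $\mathrm{OPT}(n)$ be the expected minimum cost of matching the first $n\le m$ requests offline. This is the *semi-stochastic* model of Yang and Yu [1].

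### Previous results

**Balanced markets ($m=n$).** Gupta, Guruganesh, Peng and Wajc [2] obtained the ratio $O((\log\log\log n)^2)$. Yang and Yu [1] reduced adversarial servers to random servers, and obtained $O(1)$ for smooth distributions on Euclidean cubes of dimension at least three. Constant ratios for all metrics were recently proved by Fakcharoenphol, Manurangsi and Vajanopath [3], Fan and Kang [4], and Bansal et al. [5]. The best of these ratios is 11 [5]. Constant ratios also hold for unknown $D$ [3, 6]. All these results for general metrics assume $m=n$.

**Unbalanced markets ($m\ge n$).** Yang and Yu [1] proved the following ratios. Here $\kappa=m/n$, and $\beta$ bounds the density of $D$.

| Setting | Ratio in [1] | This paper |
|---|---|---|
| Any metric, any $D$ | $O(\log^3 n)$ | $O(1)$ |
| Line or doubling metric, any $D$ | $O(\log n)$ | $O(1)$ |
| $[0,1]^2$, bounded density | $O(\sqrt{\beta\kappa\log n})$ | $O(1)$ |
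| $[0,1]^p$ with $p\ge3$, bounded density | $O((\beta\kappa)^{1/p})$ | $O(1)$ |

Constant ratios are also known when both servers and requests are uniform on a cube [8, 9]. For adversarial servers and general $D$, we know of no earlier $o(\log n)$ bound, even on the line. Yang and Yu ask for better ratios in dimensions one and two, for a constant ratio when $m=\omega(n)$, and for guarantees when $n$ is unknown.

### Our result

We answer all three questions, on every metric.

**Theorem 1.** There is an absolute constant $C$ such that the following hold for every metric space, every multiset $S$ of $m$ servers and every distribution $D$.

**(a)** For every $n\le m$, an online algorithm that knows $S,D,n$ has expected cost at most $C\cdot\mathrm{OPT}(n)$. Given the $D$-probabilities of the servers' Voronoi cells, it uses polynomially many arithmetic operations.

**(b)** A single online algorithm that knows only $S$ and $D$ has expected cost at most $C\cdot \mathrm{OPT}(n)$ on the first $n$ requests, for every $n\le m$.

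The constant is very large, and we do not improve the ratio 11 for $m=n$. Unbalanced markets with unknown $D$ remain open.

Theorem 1 does not follow by inserting the balanced results into the reduction of [1], which commits to $n$ servers in advance. Take two points at distance one, with $n$ servers at each and $D$ uniform. Then $\mathrm{OPT}(n)=0$, but every preselected set of $n$ servers costs $\Omega(\sqrt n)$.

### Outline

We split the requests into rapidly shrinking batches. After each batch, we virtually move the free servers so that they approximately cover the expected remaining demand. These moves may themselves cause later shortages, and a constant-factor loss per batch would compound.

Our main estimate, Proposition 4, rules this out. The total cost of all shortages is at most $O(\mathrm{OPT})$ plus an *arbitrarily small* multiple of the total movement. The reason is that a dual potential which is rarely nonzero has a nearly flat expectation, so earlier moves barely affect its value. Potentials that are often nonzero are replaced, using Riesz products, by equally valuable ones with nearly flat expectation (Lemma 3).

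Section 5 rounds expected demand to whole servers, and Section 6 gives the algorithm.

## 2. Preliminaries

We use two standard reductions (cf. [10, 11]).

First, replace each request by its nearest server location. This displaces the requests by at most the offline optimum in total, so a ratio $\alpha$ for the new instance gives $2\alpha+1$ for the original. **We therefore assume that $X$ is finite.**

Second, we allow the algorithm to **relocate free servers**, paying the distance moved. By the triangle inequality, making the same assignments without relocating costs no more.

### Duality

We identify multisets with measures and write $\langle w,f\rangle=\sum_x w(x)f(x)$. Let $\mathcal L$ be the set of nonnegative 1-Lipschitz functions on $X$. For a signed measure $z$ of total mass zero, $\|z\|$ denotes its transportation norm. Thus $|\langle z,f\rangle|\le L\|z\|$ for every $L$-Lipschitz $f$.

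For $w$ of total mass at most zero, linear programming duality gives
$$h(w):=\max_{f\in\mathcal L}\langle w,f\rangle=\min\{\|w+\sigma\|:\ \sigma\ge0,\ \sigma(X)=-w(X)\}.\tag{1}$$
Optimal $f$ and $\sigma$ satisfy $\langle\sigma,f\rangle=0$. The function $h$ is convex and monotone, and $h(w+z)\le h(w)+\|z\|$. For multisets with $|R|\le|V|$, the value $h(R-V)$ is the minimum cost of matching $R$ into $V$.

### Sampling noise

A *$k$-sample* $R$ consists of $k$ independent draws from $D$. Its *noise* is $\xi=R-kD$. For $g\in\mathcal L$, define
$$N_k(g)=\mathbb E\max\{\langle\xi,\varphi\rangle:\ \varphi\text{ is 1-Lipschitz},\ |\varphi|\le g\}.$$
This is the expected seminorm of a sum of independent centered vectors, so it is nondecreasing and subadditive in $k$. In particular, $N_k\le 2N_b$ when $b\ge k/2$. Also $N_0=0$ and $N_k(g)\le2k\langle D,g\rangle$.

By definition, every random $L$-Lipschitz function $\varphi$ with $|\varphi|\le Lg$ satisfies
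$$\mathbb E\langle\xi,\varphi\rangle\le LN_k(g).\tag{2}$$
If $0=G_{-1}\le G_0\le\dots\le G_j$ lie in $\mathcal L$, then
$$N_k(G_j)\le4\sum_{i=0}^j N_k\big((G_i-G_{i-1})/2\big).\tag{3}$$
To see this, split the positive and negative parts of $\varphi$ into the layers $\min(\varphi^\pm,G_i)-\min(\varphi^\pm,G_{i-1})$, and apply (2) to each layer.

Balls $B(x,r)$ are closed. Let $r_\theta(x)$ be the least $r$ with $D(B(x,r))\ge\theta$. This function is 1-Lipschitz. For $a=\min(g,r_\theta)$ and a $b$-sample $R$, put
$$\chi(x)=(a(x)-d(x,R))^+.$$
Then $\chi$ is 2-Lipschitz, $0\le\chi\le a$, and $\chi=a$ on $R$. Moreover, $\Pr(\chi(x)>0)\le b\theta$. Hence
$$\mathbb E\chi\le b\theta a,\qquad \mathbb E\langle R-bD,\chi\rangle\ge b(1-b\theta)\langle D,a\rangle.\tag{4}$$
Taking $b=k$ and $\theta=1/(2k)$, and using (2), gives
$$k\langle D,\min(g,r_{1/(2k)})\rangle\le4N_k(g).\tag{5}$$

## 3. Decay and amplification of noise

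**Lemma 2 (decay).** For $g\in\mathcal L$ and $1\le t<k$, we have $N_t(g)\le 74N_k(g)/\ln(k/t)$.

**Lemma 3 (amplification).** For every $K\ge1$ there is $L=L(K)$ with the following property. For every $k\ge1$ and $g\in\mathcal L$, there is an $L$-Lipschitz function $\psi$, determined by a $k$-sample with noise $\xi$, such that
$$0\le\psi\le Lg,\qquad\mathbb E\psi=g,\qquad\mathbb E\langle\xi,\psi\rangle\ge KN_k(g)-L\langle D,g\rangle.$$

Lemma 2 is not new: it follows, with a better constant, from the growth bound of [5, Lemma 12]. We include a short proof, because it uses an identity that we need for Lemma 3.

### 3.1 An identity for random matchings

Fix $g$ and consider the pseudometric $\rho(x,y)=\min\{d(x,y),g(x)+g(y)\}$. Up to additive constants, its 1-Lipschitz functions are exactly those in the definition of $N_k(g)$. Indeed, such a function satisfies $\max(\varphi-g)\le\min(\varphi+g)$. Thus $N_k(g)=\mathbb E\|\xi\|_\rho$.

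Let $x_1,\dots,x_k,y_1,\dots,y_k$ be independent draws from $D$, and put $w=\sum_i(\delta_{x_i}-\delta_{y_i})$. Define
$$B_k=\mathbb E\|w\|_\rho,\qquad\beta_k=B_k/k,\qquad\Delta_k=B_k-B_{k-1}.$$
Jensen's inequality and the triangle inequality give $N_k(g)\le B_k\le2N_k(g)$.

Let $p(u,v)=\|w+\delta_u-\delta_v\|_\rho-\|w\|_\rho$. By the shortest augmenting path theorem for minimum-cost flow, $p$ is the shortest-path distance in the residual network of an optimal matching. So $p$ satisfies the triangle inequality, $p(u,u)=0$ and $p\le\rho$. Also $p(y,x)\le-\rho(x,y)$ for each matched pair $(x,y)$. This has two consequences:

- $\gamma(u,v)=p(u,v)+p(v,u)$ is a pseudometric bounded by $2\rho$.
- $p(x,z)-p(y,z)=\rho(x,y)$ for every matched pair $(x,y)$ and every $z$.

The second gives $\|w\|_\rho=\sum_i(p(x_i,x_1)-p(y_i,x_1))$. By definition, $\mathbb Ep(y_i,x_1)=-\Delta_k$. Taking expectations, we obtain
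$$\beta_k=\Delta_k+s_k,\qquad\text{where } s_k:=\frac1{2k^2}\sum_{i,l}\mathbb E\gamma(x_i,x_l)\ge0.\tag{6}$$
For fresh independent $x,x'\sim D$, we also have
$$\Delta_{k+1}=\mathbb Ep(x,x')=\tfrac12\mathbb E\gamma(x,x')\ge0.\tag{7}$$
For $k\ge2$, (6) rearranges to $s_k=(k-1)(\beta_{k-1}-\beta_k)$. In particular, $B_k$ is nondecreasing and $\beta_k$ is nonincreasing.

### 3.2 Proof of Lemma 2

Let $u(x)=\sum_zD(z)\gamma(x,z)$. This function is nonnegative and 2-Lipschitz for $\rho$. We have $s_k\le\mathbb Eu(x_1)$ by the triangle inequality, and $\mathbb E\langle D,u\rangle=2\Delta_{k+1}$ by (7).

Extend $x_1,\dots,x_k$ to a $4k$-sample and match it optimally to a fresh $4k$-sample, breaking ties symmetrically. The first $k$ edges cost $k\beta_{4k}$ in expectation. The sum of $u$ over their fresh endpoints is at most its sum over the whole fresh sample. Therefore
$$k\,\mathbb Eu(x_1)\le4k\,\mathbb E\langle D,u\rangle+2k\beta_{4k}.$$
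By (6), $\beta_k\le\Delta_k+8\Delta_{k+1}+2\beta_{4k}$.

Write $\Sigma=\sum_{i\le k}\beta_i$. Monotonicity of $\beta$ gives $\sum_{i\le k}\beta_{4i}\le(\Sigma+3B_k)/4$ and $B_{k+1}\le2B_k$. Summing the previous inequality over the indices up to $k$ yields $\Sigma\le17B_k+(\Sigma+3B_k)/2$. Hence $B_t\ln(k/t)\le\Sigma\le37B_k$. ∎

### 3.3 Proof of Lemma 3

**Step 1: either smaller samples carry more noise per point, or the noise is local.** Let $q\ge3$ be an integer and let $k\ge576q$. Put $\ell=\lfloor k/q\rfloor$, $\theta=288q/k\le\frac12$ and $a=\min(g,r_\theta)$. We claim that
$$N_k(g)\le\frac{112}{\ln(q/2)}\,qN_\ell(g)+96k\langle D,a\rangle+10^5q\langle D,g\rangle.\tag{8}$$

Let $r(x)$ be the analogue of $r_\theta(x)$ for $\rho$. We cluster by the filtering method from facility location, which is also used in [4]. Scan the points in order of increasing $r$. Make $z$ a center if no earlier center is within $\rho$-distance $2r(z)$. Then assign each point to a nearest center. Each point $x$ is within $2r(x)$ of its center. The cell of a center $z$ contains its $\rho$-ball of radius $r(z)$, so it has mass at least $\theta$.

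Fix $t$ with $\ell<t<k$, and use the construction of Section 3.1 with sample size $t$. The function $v(x)=\frac1t\sum_l\gamma(x,x_l)$ is nonnegative and 2-Lipschitz for $\rho$. It satisfies $\mathbb Ev(x_i)=2s_t$, and (7) gives $\Delta_{t+1}\le\mathbb E\langle D,v\rangle$.

Let $t'=\lfloor t/2\rfloor\ge t/3$. Call a cell $W$ *good* if it contains at least $t'D(W)/2$ of $x_1,\dots,x_{t'}$. By Chebyshev's inequality, each cell is bad with probability at most $4/(t'\theta)\le1/24$.

If $x$ and $x_i$ share a cell, then $v(x)\le v(x_i)+4r(x_i)+4r(x)$. Average this over the points $x_i$, $i\le t'$, in the cell. The good cells then contribute to $\mathbb E\langle D,v\rangle$ at most
$$\frac2{t'}\sum_{i\le t'}\mathbb E[v(x_i)+4r(x_i)]+4\langle D,r\rangle=4s_t+12\langle D,r\rangle.$$

For the bad cells, optimally couple $D$ with the empirical distribution of $x_{t'+1},\dots,x_{2t'}$. This coupling has expected cost at most $\beta_{t'}\le3\beta_t$, and it is independent of which cells are bad. So the bad cells contribute at most $2s_t+2\cdot\frac1{24}\cdot3\beta_t$.

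Together, these bounds give $\Delta_{t+1}\le6s_t+12\langle D,r\rangle+\beta_t/4$. Since $\Delta_{t+1}=\beta_{t+1}-s_{t+1}\ge\beta_t/2-s_{t+1}$ and $\beta_t\ge\beta_k$, we get
$$\beta_k/4-12\langle D,r\rangle\le6s_t+s_{t+1}.$$
Divide by $t$ and sum over $\ell<t<k$. Both $\sum s_t/t$ and $\sum s_{t+1}/t$ are at most $\beta_\ell$ by telescoping, while $\sum1/t\ge\ln(q/2)$. Thus
$$N_k(g)\le k\beta_k\le48k\langle D,r\rangle+\frac{28k\beta_\ell}{\ln(q/2)}.$$
Here $k\beta_\ell\le4qN_\ell(g)$.

It remains to bound $\langle D,r\rangle$. Let $\alpha$ be least with $D(g\le\alpha)\ge\theta$. Then $\alpha\le2\langle D,g\rangle$ and $r\le\min(r_\theta,g+\alpha)$. Where $g\ge\alpha$, this gives $r\le2a$. The remaining points have mass less than $\theta$ and satisfy $r\le2\alpha$. Hence $\langle D,r\rangle\le2\langle D,a\rangle+4\theta\langle D,g\rangle$, which proves (8).

**Step 2: Riesz products.** Suppose $\varphi_1,\dots,\varphi_s$ are mean-zero random functions determined by disjoint blocks of the sample. Suppose each is $A$-Lipschitz and satisfies $-g\le\varphi_i\le Ag$. Define
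$$\psi=g\prod_{i=1}^s(1+\varphi_i/g),$$
with $\psi=0$ where $g=0$.

The map $(u,v_1,\dots,v_s)\mapsto u\prod_i(1+v_i/u)$ has bounded gradient on the convex cone $\{u>0,\ -u\le v_i\le Au\}$, and it extends continuously to the origin. So $\psi$ is $L$-Lipschitz and $0\le\psi\le Lg$, where $L$ depends only on $s$ and $A$. Let $\xi_i$ be the noise of block $i$. Independence gives
$$\mathbb E\psi=g,\qquad\mathbb E\langle\xi,\psi\rangle=\sum_i\mathbb E\langle\xi_i,\varphi_i\rangle.$$

We use this construction twice.

- Take $q$ blocks of size $\ell$. Let $\varphi_i^*$ attain the maximum defining $N_\ell(g)$ on block $i$, and put $\varphi_i=(\varphi_i^*-\mathbb E\varphi_i^*)/2$. Then $\mathbb E\langle\xi,\psi\rangle=qN_\ell(g)/2$.
- For an integer $q'$ with $576q\le q'\le k$, take $q'$ blocks of size $b=\lfloor k/q'\rfloor$. Then $144q/q'\le b\theta\le\frac12$. Put $\varphi_i=(\chi_i-\mathbb E\chi_i)/(b\theta)$, with $\chi_i$ as in (4). By (4), the hypotheses hold with $A=q'$, and $\mathbb E\langle\xi,\psi\rangle\ge q'k\langle D,a\rangle/(576q)$.

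Choose $q$ with $\ln(q/2)\ge448K$, and then $q'=\lceil96\cdot1152Kq\rceil$. For $k\ge q'$, (8) shows that the average of the two products satisfies the lemma. For $k<q'$, take $\psi=g$ and use $N_k(g)\le2q'\langle D,g\rangle$. ∎

## 4. The main estimate

Write $\mathrm{OPT}=\mathrm{OPT}(n)$. Let $\Lambda\ge2$ and $\tau\ge1$ be integers, and suppose $n\ge\tau+2$. Set aside the last $\tau$ requests. Put $k_0=n-\tau$. Let $k_{j+1}=\lfloor k_j/\Lambda\rfloor$ if this is at least 2, and $k_{j+1}=0$ otherwise. Let $J$ be the first index with $k_J=0$.

Divide the first $k_0$ requests into consecutive batches $R_0,\dots,R_{J-1}$, of sizes $b_j=k_j-k_{j+1}\ge k_j/2$. Let $\xi_j=R_j-b_jD$, and let $\mathcal F_j$ be generated by the batches before $R_j$. Put
$$w=\sum_{j<J}R_j-S,\qquad w_j=\mathbb E[w\mid\mathcal F_j]=\sum_{i<j}R_i+k_jD-S.$$
Then $w-w_j$ is the noise of a $k_j$-sample independent of $\mathcal F_j$.

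A *plan* is a sequence $\sigma_0,\dots,\sigma_J$ of nonnegative measures of mass $m-k_0$, where $\sigma_j$ is $\mathcal F_j$-measurable. It describes a fractional configuration $k_jD+\sigma_j$ of free servers, with surplus $\sigma_j$. Put $\mu_j=w_j+\sigma_j$, $\mu_{-1}=0$ and $z_j=\mu_j-\mu_{j-1}$. The *movement* and *shortage cost* of the plan are
$$M=\sum_{j=0}^J\mathbb E\|z_j\|,\qquad T=\sum_{j<J}\mathbb E\,h(\xi_j-\sigma_j).$$

**Proposition 4.** For every $\eta\in(0,1]$ there are $\Lambda,\tau,C_\eta$, depending only on $\eta$, such that every plan satisfies
$$T\le C_\eta\mathrm{OPT}+\eta M.$$

**Proof.** We use three elementary facts.

*Test functions.* The last $\tau$ requests are independent of $\mathcal F_J$. So, by (1), every $\mathcal F_J$-measurable nonnegative $L$-Lipschitz function $\Theta$ satisfies
$$\mathbb E\langle w,\Theta\rangle+\tau\,\mathbb E\langle D,\Theta\rangle\le L\cdot\mathrm{OPT}.\tag{9}$$

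*Flatness.* Suppose $\Phi_j\ge0$ are random $L$-Lipschitz functions with $\sum_j\Pr(\Phi_j(x)>0)\le p$ for every $x$. Then $\mathbb E\sum_j\Phi_j$ is $Lp$-Lipschitz, because $\Phi_j(x)-\Phi_j(y)\le Ld(x,y)\mathbf 1\{\Phi_j(x)>0\}$. The same holds conditionally.

*Quantiles.* For a random $L$-Lipschitz function $\Phi\ge0$, define
$$Q_p(\Phi\mid\mathcal F)(x)=\min\{s\ge0:\ \Pr(\Phi(x)>s\mid\mathcal F)\le p\}.$$
This function is $L$-Lipschitz. Conditionally on $\mathcal F$, the value $\Phi(x)$ exceeds it with probability at most $p$, and is at least as large as it with probability at least $p$.

We will choose constants $0<\varepsilon\le\delta\le\frac12$ at the end.

**Step 1: the maximum potential.** Let $f_j\in\mathcal L$ be an $\mathcal F_{j+1}$-measurable maximizer for $h(\xi_j-\sigma_j)$. Put $F_j=\max_{i\le j}f_i$, $F_{-1}=0$ and $F=F_{J-1}$.

Since $F_j-F_{j-1}=f_j-\min(f_j,F_{j-1})$, optimality of $f_j$ gives $\langle\xi_j-\sigma_j,F_j-F_{j-1}\rangle\ge0$. Using $w_{j+1}=\mu_j+\xi_j-\sigma_j$, we get
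$$\mathbb E\langle w,F\rangle\ge\sum_{j<J}\mathbb E\langle\mu_j,F_j-F_{j-1}\rangle=\sum_{i<J}\mathbb E\langle z_i,F-F_{i-1}\rangle\ge-2M.\tag{10}$$
By (9), it follows that $\mathbb E\langle D,F\rangle\le(\mathrm{OPT}+2M)/\tau$.

**Step 2: the part that is predictable one batch early is negligible.** For $0\le j\le J$, define
$$G_j=\max_{i\le j}Q_\varepsilon(F\mid\mathcal F_i),\qquad H_j=(G_j-G_{j-1})/2,$$
where $G_{-1}=0$. These are $\mathcal F_j$-measurable members of $\mathcal L$. We have $G_{j+1}\ge f_j$ and $G_J\ge F$. Put
$$P=\sum_j\mathbb EN_{k_j}(H_j),\qquad Y=\sum_j\mathbb EN_{k_j}(G_{j-1}).$$
We will bound $P$, and deduce that $Y$ is small.

The layers $U_j=\min(F,G_j)-\min(F,G_{j-1})$ are 2-Lipschitz, lie between $0$ and $2H_j$, and sum to $F$. Where $H_j>0$, the function $G_j$ equals $Q_\varepsilon(F\mid\mathcal F_j)$. Hence $\mathbb E[U_j\mid\mathcal F_j]\ge2\varepsilon H_j$. In particular,
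$$\sum_j\mathbb E\langle D,H_j\rangle\le\frac{\mathrm{OPT}+2M}{\varepsilon\tau}.\tag{11}$$

Next write $\sigma_j=\mu_j+(w-w_j)-w$. Using (2) and (10),
$$\sum_j\mathbb E\langle\sigma_j,U_j\rangle\le\sum_i\mathbb E\langle z_i,(F-G_{i-1})^+\rangle+2P-\mathbb E\langle w,F\rangle\le4M+2P.$$
Therefore $\sum_j\mathbb E\langle\sigma_j,H_j\rangle\le(2M+P)/\varepsilon$.

For $j<J$, condition on $\mathcal F_j$ and apply Lemma 3 to $H_j$ and the batch $R_j$, with $K=4/\varepsilon$. Write $L_1=L(4/\varepsilon)$. The resulting function, divided by $L_1$, lies in $\mathcal L$. Since $N_{k_j}\le2N_{b_j}$, we obtain
$$\frac2\varepsilon N_{k_j}(H_j)\le L_1\mathbb E[h(\xi_j-\sigma_j)\mid\mathcal F_j]+\langle\sigma_j,H_j\rangle+L_1\langle D,H_j\rangle.$$
Sum over $j$ and take expectations. The left side becomes $2P/\varepsilon$, and $P$ appears on the right with coefficient only $1/\varepsilon$. With (11), this gives $P\le A_\varepsilon(T+M+\mathrm{OPT})$, where $A_\varepsilon$ depends only on $\varepsilon$.

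Finally, apply (3) and then Lemma 2 repeatedly. If $\ln\Lambda\ge148$, then
$$Y\le4\sum_{i<j}\mathbb EN_{k_j}(H_i)\le4P\sum_{s\ge1}\Big(\frac{74}{\ln\Lambda}\Big)^s\le\frac{600A_\varepsilon}{\ln\Lambda}(T+M+\mathrm{OPT}).\tag{12}$$

**Step 3: flatten the remaining part.** Let $\tilde f_j=(f_j-G_{j-1})^+$, which is 2-Lipschitz. Applying (2) to $\min(f_j,G_{j-1})$ and using $\sigma_j\ge0$ gives
$$T\le Y+\sum_{j<J}\mathbb E\langle\xi_j-\sigma_j,\tilde f_j\rangle.$$

Put $g_j=\frac12Q_\delta(\tilde f_j\mid\mathcal F_j)\in\mathcal L$. Since $\Pr(f_j(x)>G_j(x)\mid\mathcal F_j)\le\varepsilon\le\delta$, we have $g_j\le H_j$. Conditionally on $\mathcal F_j$, let $\pi_j$ be the function given by Lemma 3 for $g_j$, the batch $R_j$ and $K=2/\delta$. Define
$$\psi_j=(\tilde f_j-2g_j)^++\delta\pi_j,\qquad L_2=4+L(2/\delta).$$
Then $\psi_j$ is $\mathcal F_{j+1}$-measurable and $L_2$-Lipschitz, and $0\le\psi_j\le L_2G_{j+1}$. By flatness, $\mathbb E[\psi_j\mid\mathcal F_j]$ is $5\delta$-Lipschitz.

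Passing from $\tilde f_j$ to $\psi_j$ replaces $\min(\tilde f_j,2g_j)$ by $\delta\pi_j$. These two functions satisfy
$$\mathbb E[\langle\xi_j-\sigma_j,\min(\tilde f_j,2g_j)\rangle\mid\mathcal F_j]\le2N_{b_j}(g_j)-2\delta\langle\sigma_j,g_j\rangle,$$
$$\mathbb E[\langle\xi_j-\sigma_j,\delta\pi_j\rangle\mid\mathcal F_j]\ge2N_{b_j}(g_j)-\delta\langle\sigma_j,g_j\rangle-L_2\langle D,g_j\rangle.$$
With (11), this gives
$$T\le Y+\frac{L_2(\mathrm{OPT}+2M)}{\varepsilon\tau}+\sum_{j<J}\mathbb E\langle\xi_j-\sigma_j,\psi_j\rangle.\tag{13}$$

We next show that, for all $i\ge0$ and $x\in X$,
$$\sum_{j>i}\Pr(\psi_j(x)>0\mid\mathcal F_i)\le8\varepsilon/\delta.\tag{14}$$
Let $E_j=\{\tilde f_j(x)>0\}\in\mathcal F_{j+1}$. If some $E_j$ with $j>i$ occurs, then $F(x)>G_i(x)$. This has probability at most $\varepsilon$ given $\mathcal F_i$. In particular, after $E_j$ occurs, a later occurrence with the same parity has probability at most $\varepsilon$ given $\mathcal F_{j+1}$. Counting each parity separately,
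$$\sum_{j>i}\Pr(E_j\mid\mathcal F_i)\le\frac{2\varepsilon}{1-\varepsilon}\le4\varepsilon.$$
If $\psi_j(x)>0$, then either $E_j$ occurs or $g_j(x)>0$. The latter means $\Pr(E_j\mid\mathcal F_j)>\delta$. Markov's inequality now gives (14).

By flatness and (14), the function $\mathbb E[\sum_{j\ge i}\psi_j\mid\mathcal F_i]$ is $(5\delta+8L_2\varepsilon/\delta)$-Lipschitz. Each $z_i$ is $\mathcal F_i$-measurable, and $\xi_j-\sigma_j=w_{j+1}-\sum_{i\le j}z_i$. Hence
$$\sum_{j<J}\mathbb E\langle\xi_j-\sigma_j,\psi_j\rangle\le\sum_{j<J}\mathbb E\langle w,\psi_j\rangle+(5\delta+8L_2\varepsilon/\delta)M.\tag{15}$$

**Step 4: combine the $\psi_j$ into one test function.** Set $\psi_j=0$ for $j\ge J$, and let
$$e_j=\min\big(\psi_j,\ \max_{s\ge1}\psi_{j+3s}\big).$$
Within each residue class modulo 3, the sum of $\psi_j-e_j$ telescopes to the maximum of the $\psi_j$ in that class. So $\sum_j(\psi_j-e_j)$ is nonnegative and $3L_2$-Lipschitz. By (9),
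$$\sum_j\mathbb E\langle w,\psi_j\rangle\le3L_2\mathrm{OPT}+\sum_j\mathbb E\langle w,e_j\rangle.\tag{16}$$

The function $e_j$ vanishes unless $j+3<J$. In that case write $w=\mu_{j+2}-\sigma_{j+2}+(w-w_{j+2})$. Since $e_j$ is $L_2$-Lipschitz and $0\le e_j\le L_2G_{j+1}$, (2) gives
$$\sum_j\mathbb E\langle w,e_j\rangle\le L_2Y+\sum_i\mathbb E\Big\langle z_i,\sum_{j\ge i-2}e_j\Big\rangle.$$
Fix $i$ and $x$. Map each $j\ge i-2$ with $e_j(x)>0$ to the next index $l$ in its residue class with $\psi_l(x)>0$. This map is injective, and $l>i$. So, by (14) and flatness, the last sum is at most $(8L_2\varepsilon/\delta)M$.

**Step 5: choose the constants.** Combining this bound with (13), (15) and (16),
$$T\le3L_2\mathrm{OPT}+\Big(5\delta+\frac{16L_2\varepsilon}\delta\Big)M+(1+L_2)Y+\frac{L_2(\mathrm{OPT}+2M)}{\varepsilon\tau}.$$
Choose the constants in this order:

1. $\delta=\eta/40$, which fixes $L_2$.
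2. $\varepsilon\le\delta$ with $16L_2\varepsilon/\delta\le\eta/8$, which fixes $A_\varepsilon$.
3. $\Lambda$ with $\ln\Lambda\ge148$ and $600(1+L_2)A_\varepsilon/\ln\Lambda\le\eta/8$.
4. $\tau$ with $2L_2/(\varepsilon\tau)\le\eta/8$.

By (12), $T\le(3L_2+1)\mathrm{OPT}+\eta M/2+T/8$. Since $T$ is finite, the proposition follows. ∎

## 5. Reserving whole servers

We represent the fractional demand $kD$ by $k$ sets. Each set asks for one server located anywhere in it.

**Lemma 5.** There is an absolute constant $A$ with the following property. For every $k\ge2$, one can construct in polynomial time nonempty sets $C_1,\dots,C_k\subseteq X$ such that:

**(i)** $\#\{i:C_i\subseteq W\}\le kD(W)+\frac12$ for every $W\subseteq X$.

**(ii)** $k\langle D,f\rangle-\sum_i\min_{C_i}f\le A\,N_k(f)$ for every $f\in\mathcal L$.

**Proof.** In this proof, "mass" refers to the measure $kD$ unless another measure is named. All implicit constants are absolute.

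**Construction.** Let $B^*$ be a ball of least radius $r^*$ whose complement has mass $\zeta\le\frac12$. Put $\nu=kD(\cdot\mid B^*)$. Then $\nu\le2kD$, and $\nu(W)\le kD(W)+\frac12$ for every $W$.

For $i=1,\dots,k$, choose a ball of least radius $\ell_i$ that contains at least one unit of the remaining part of $\nu$. Remove a unit submeasure $\nu_i$ from that ball, and let $C_i$ be its support. If $C_i\subseteq W$, then $\nu_i(W)=1$. This proves (i).

**Reduction of (ii) to a packing bound.** Fix $f\in\mathcal L$. If $\zeta>0$, let $f_{\rm in}$ and $f_{\rm out}$ be the conditional means of $f$ inside and outside $B^*$. Then $\langle kD-\nu,f\rangle=\zeta(f_{\rm out}-f_{\rm in})$. The number $I$ of points of a $k$-sample outside $B^*$ satisfies $\mathbb E|I-\zeta|=2\zeta\Pr(I=0)\ge\zeta$. Conditioning on $I$ therefore gives
$$|\langle kD-\nu,f\rangle|\le\mathbb E|\langle\xi,f\rangle|\le N_k(f).$$
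This also holds trivially if $\zeta=0$.

The radii $\ell_i$ are nondecreasing and at most $r^*$. Put $\lambda_r=\sum_{\ell_i>r}\nu_i$. By the greedy choice, every ball of radius $r$ has $\lambda_r$-measure less than 1. Moreover,
$$\langle\nu,f\rangle-\sum_i\min_{C_i}f\le2\sum_i\langle\nu_i,\min(f,\ell_i)\rangle\le2\sum_r r\,\lambda_r(f>r).$$
Here and below, $r$ ranges over the integer powers of two that are smaller than $r^*$.

Call $x$ *light* at scale $r$ if $B(x,r/8)$ has mass less than $\frac12$. A light point with $f(x)>r$ satisfies $r<8\min(f(x),r_{1/(2k)}(x))$. So, by (5), light points contribute $O(N_k(f))$ to the last sum.

Among the other points with $f>r$, choose a maximal set $Z_r$ with pairwise distances greater than $r$. The balls of radius $r$ around $Z_r$ cover these points. It thus suffices to prove
$$\sum_r r|Z_r|=O(N_k(f)).\tag{17}$$

**A lower bound on $N_k(f)$.** Consider disjoint balls $B(z,t_z+a_z)$, with $f\ge a_z$ on each. Suppose that $B(z,t_z)$ and the complement of $B(z,t_z+a_z)$ both have mass at least $u\ge\frac12$. We claim that
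$$\sqrt u\sum_z a_z=O(N_k(f)).\tag{18}$$

Let $\varphi_z=\min\{a_z,(t_z+a_z-d(z,\cdot))^+\}$. Every signed sum of these functions is 2-Lipschitz and bounded in absolute value by $f$. Hence $\sum_z\mathbb E|\langle\xi,\varphi_z\rangle|\le2N_k(f)$.

For each $z$, write $D$ as a mixture with a component of weight $2u/k$ on which $\varphi_z$ equals $0$ or $a_z$ with equal probability. Condition on which draws use this component, and on the values of all other draws. Then $\langle\xi,\varphi_z\rangle$ is a constant plus $a_z/2$ times a sum of $I$ independent random signs, where $I\sim\mathrm{Bin}(k,2u/k)$. By symmetry and Khintchine's inequality, its conditional expected absolute value is at least $(a_z/2)\sqrt{I/3}$. Hölder's inequality gives
$$\mathbb E\sqrt I\ge(\mathbb EI)^{3/2}/(\mathbb EI^2)^{1/2}\ge\sqrt u.$$
This proves (18).

**Proof of (17).** For $i\ge0$, put
$$t_i=\frac14-\frac1{8(i+1)},\qquad\omega_i=t_{i+1}-t_i=\frac1{8(i+1)(i+2)}.$$
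For $z\in Z_r$, define the *class* of the pair $(z,r)$ as the least $i\ge0$ for which $B(z,t_{i+1}r)$ has mass less than $2^i$. Then $B(z,t_ir)$ has mass at least $2^{i-1}$. For $i=0$, this holds because $z$ is not light.

First consider together all classes with $2^i>k/2$. At each scale, their balls $B(z,r/4)$ are disjoint and have mass greater than $k/4$. So the sum of $r$ over these pairs is at most six times the largest such $r$. Apply (18) to one pair of largest scale, with $t_z=a_z=r/4$ and $u=\frac12$. The complement condition holds because $r<r^*$. These classes therefore contribute $O(N_k(f))$.

Now fix a class $i$ with $2^i\le k/2$. Divide the scales into $\lceil\log_2(1/\omega_i)\rceil$ groups, so that distinct scales in a group differ by a factor of at least $1/\omega_i$. Associate with $(z,r)$ the ball $B(z,(t_i+\omega_i/2)r)$. Balls at the same scale are disjoint. Within a group, scan the pairs by decreasing scale, and keep a pair if its ball is disjoint from those already kept.

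The ball of a discarded pair $(z',r')$ meets that of a kept pair $(z,r)$ with $r'\le\omega_ir$. Its diameter is at most $r'/2$, so it lies inside $B(z,t_{i+1}r)$. That ball has mass less than $2^i$, while each discarded ball has mass at least $2^{i-1}$. Thus each kept pair accounts for at most one discarded pair at each smaller scale. The sum of $r$ over the group is therefore at most twice the sum over its kept pairs.

Apply (18) to the kept pairs, with $t_z=t_ir$, $a_z=\omega_ir/2$ and $u=2^{i-1}$. The complements have mass at least $k-2^i\ge u$. Class $i$ contributes
$$O\big(\omega_i^{-1}\log(1/\omega_i)\,2^{-i/2}N_k(f)\big).$$
This is summable over $i$, which proves (17). ∎

## 6. The algorithm

Let $A$ be the constant of Lemma 5. Take $\Lambda$ and $\tau$ from Proposition 4 with $\eta=1/(4+32A)$. These are absolute constants. Assume for now that $n\ge\tau+2$, and use the batches of Section 4.

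### 6.1 An algorithm that sees one batch at a time

Let $V$ be a multiset of free servers and $R$ a multiset of requests, with $|R|+k\le|V|$. The operation $\mathrm{Step}(V,R,k)$ is as follows.

1. Take the sets $C_1,\dots,C_k$ of Lemma 5, or no sets if $k=0$.
2. Assign the requests and the sets to distinct servers at minimum total cost. Assigning $C_i$ to a server $v$ costs $d(v,C_i)$.
3. Serve the requests. Move the server assigned to each $C_i$ to a nearest point of $C_i$, where it remains free.

**Lemma 6.** $\mathrm{Step}(V,R,k)$ costs at most $2h(R+kD-V)$.

**Proof.** Let $c$ be its cost, and let $p_v\ge0$ be optimal dual prices for the servers. Put $f(x)=\min_v(d(x,v)+p_v)$. Then $f\in\mathcal L$ and $f(v)\le p_v$. Strong duality gives
$$c\le\langle R-V,f\rangle+\sum_i\min_{C_i}f=\int_0^\infty I(s)\,ds,$$
where $W_s=\{f>s\}$ and $I(s)=(R-V)(W_s)+\#\{i:C_i\subseteq W_s\}$.

The number $I(s)$ is an integer. Whenever it is positive, Lemma 5(i) gives
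$$(R+kD-V)(W_s)\ge I(s)-\tfrac12\ge I(s)/2.$$
The function $f'(x)=\int_0^{f(x)}\mathbf 1\{I(s)>0\}\,ds$ lies in $\mathcal L$, and it satisfies $\langle R+kD-V,f'\rangle\ge c/2$. ∎

The batch algorithm first runs $\mathrm{Step}(S,\emptyset,k_0)$, obtaining free servers $V_0$. For $j=0,\dots,J-1$, it runs $\mathrm{Step}(V_j,R_j,k_{j+1})$, obtaining $V_{j+1}$ at cost $c_j$. Note that
$$\|R_j+V_{j+1}-V_j\|\le c_j.\tag{19}$$
Similarly, $\|V_0-S\|$ is at most the cost of the initial step. Let $\Gamma$ be the expected total cost, including the initial step.

**Lemma 7.** $\Gamma=O(\mathrm{OPT})$.

**Proof.** Let $\sigma_j$ attain the minimum in (1) for $k_jD-V_j$. Its mass is $|V_j|-k_j=m-k_0$, so these measures form a plan. Put $y_j=k_jD-V_j+\sigma_j$. Then $y_J=0$.

Fix $j<J$, condition on $\mathcal F_j$, and let $f$ be a maximizer for $h(k_jD-V_j)$. The multiset $V_j$ has a distinct server in each of the $k_j$ reserve sets. So Lemma 5(ii) gives
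$$\|y_j\|=\langle k_jD-V_j,f\rangle\le AN_{k_j}(f)\le2AN_{b_j}(f).$$
Let $\varphi$ attain the maximum defining $N_{b_j}(f)$ for the noise $\xi_j$. Since $\langle\sigma_j,f\rangle=0$, the function $(f+\varphi)/2\in\mathcal L$ vanishes on the support of $\sigma_j$. Using it in (1) gives $N_{b_j}(f)\le2\mathbb E[h(\xi_j-\sigma_j)\mid\mathcal F_j]$. Hence
$$\sum_j\mathbb E\|y_j\|\le4AT.$$

By Lemma 6 and Jensen's inequality, the initial step costs at most $2h(k_0D-S)\le2\,\mathrm{OPT}$. Lemma 6 also gives
$$c_j\le2h(\xi_j-\sigma_j+y_j)\le2h(\xi_j-\sigma_j)+2\|y_j\|.$$
Therefore $\Gamma\le2\,\mathrm{OPT}+(2+8A)T$.

Finally, $\mu_j=(\sum_{i<j}R_i+V_j-S)+y_j$. By (19),
$$M\le\Gamma+2\sum_j\mathbb E\|y_j\|\le2\,\mathrm{OPT}+(2+16A)T.$$
Proposition 4 now yields $T\le(C_\eta+1)\mathrm{OPT}+T/2$. Thus $T$, and hence $\Gamma$, is $O(\mathrm{OPT})$. ∎

### 6.2 Serving a batch online

We use the resampling rule of Chen, Kanoria, Kumar and Zhang [7]. Let $\Phi_K(V)=\mathbb E\,h(R-V)$, where $R$ is a $K$-sample.

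**Lemma 8.** If $b\le K\le|V|$, then $b$ requests can be served online from $V$ at expected cost at most $\frac{K+1}{K-b+1}\Phi_K(V)$.

**Proof.** Use a counter $\ell=K,K-1,\dots,K-b+1$. When a request $x$ arrives, draw $\ell-1$ imaginary requests. Match all $\ell$ requests optimally into the current free servers $V'$, breaking ties symmetrically. Give $x$ its partner $s$. By exchangeability, the expected cost given $V'$ is $\Phi_\ell(V')/\ell$.

For a fresh $(\ell-1)$-sample $R'$,
$$h(R'-(V'-\delta_s))\le h(R'+\delta_x-V')+d(x,s).$$
Hence $\mathbb E[\Phi_{\ell-1}(V'-\delta_s)\mid V']\le(1+1/\ell)\Phi_\ell(V')$. By induction, the step with counter $\ell$ has expected cost at most $\frac{K+1}{\ell(\ell+1)}\Phi_K(V)$. Summing over $\ell$ proves the lemma. ∎

### 6.3 Proof of Theorem 1(a)

If $n<\tau+2$, apply Lemma 8 with $K=b=n$. Otherwise, simulate the batch algorithm, starting with the relocation to $V_0$.

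For each $j\le J-2$, serve $R_j$ online from $V_j$ using Lemma 8, with $b=b_j$ and $K=b_j+b_{j+1}\le k_j$. Let $o_j$ be the cost. Since $b_{j+1}\ge k_j/(4\Lambda)$, the factor in Lemma 8 is at most $4\Lambda$. By (19), $h(R_j+R_{j+1}-V_j)\le c_j+c_{j+1}$. Therefore
$$\sum_j\mathbb Eo_j\le8\Lambda\Gamma.$$
When the batch ends, compute $V_{j+1}$ and relocate the free servers to it. By (19) and the triangle inequality, this costs at most $o_j+c_j$.

After reaching $V_{J-1}$, there remain $k_{J-1}+\tau<2\Lambda+\tau$ requests. Serve them using Lemma 8, with $K=b$ equal to their number. Let $R$ denote all $n$ requests and $R^{\rm rest}$ these last ones. Then
$$h(R^{\rm rest}-V_{J-1})\le h(R-S)+\Big\|\sum_{j<J-1}R_j+V_{J-1}-S\Big\|.$$
So this stage has expected cost at most $(2\Lambda+\tau)(\mathrm{OPT}+\Gamma)$.

The expected total cost is at most
$$(1+16\Lambda)\Gamma+(2\Lambda+\tau)(\mathrm{OPT}+\Gamma),$$
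which is $O(\mathrm{OPT})$ by Lemma 7. The algorithm only samples, builds the sets of Lemma 5, and solves minimum-cost assignment problems, so it uses polynomially many operations. ∎

### 6.4 Proof of Theorem 1(b)

We use doubling on the nondecreasing function $\mathrm{OPT}(\cdot)$. Put $n_0=0$. While $n_i<m$, let $n_{i+1}$ be the largest $n\le m$ with $\mathrm{OPT}(n)\le2\,\mathrm{OPT}(n_i+1)$. Let $\mathcal A_i$ be the algorithm of part (a) for horizon $n_i$, implemented without relocations, and let $\alpha$ be the constant from part (a).

Follow $\mathcal A_i$ until $n_i$ requests have arrived. If another request arrives, simulate $\mathcal A_{i+1}$ on the earlier requests. Relocate the free servers to its free configuration, and continue with $\mathcal A_{i+1}$. Both algorithms have served the same requests, so this relocation costs at most the sum of their costs so far.

Suppose $n_{l-1}<n\le n_l$. The total cost is at most twice the sum of the costs of $\mathcal A_1,\dots,\mathcal A_l$. The values $\mathrm{OPT}(n_{i-1}+1)$ at least double with $i$. So the expected cost is at most
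$$2\alpha\sum_{i\le l}\mathrm{OPT}(n_i)\le4\alpha\sum_{i\le l}\mathrm{OPT}(n_{i-1}+1)\le8\alpha\,\mathrm{OPT}(n).\qquad∎$$
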